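\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,mathtools,enumerate}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\norm}[1]{\Vert #1\Vert}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Sharp growth thresholds for 2D Euler]{Sharp growth thresholds at infinity for bounded vorticity solutions to the 2D Euler equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the 2D Euler equations in the plane with bounded vorticity and with velocity of size $O(h(|x|))$, where $h$ is sublinear. We show that every such initial velocity has a global solution of the same growth, unique up to a change of reference frame, if and only if $h(r)=O(r/\log r)$. Uniqueness up to a change of frame holds among all sublinear solutions if and only if $\int^\infty h(r)r^{-2}\,dr<\infty$. Earlier results for general bounded vorticity required growth slower than $|x|^{1/2}$. For velocities that are merely $o(|x|)$, both existence and uniqueness fail, even for smooth data.
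\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{S:Intro}

\noindent The motion of an ideal incompressible fluid filling the plane is governed by
\begin{equation}\label{e:Euler}
\partial_t u+u\cdot\nabla u+\nabla p=0,\qquad \dv u=0,\qquad u(0)=u^0,
\end{equation}
where $u$ is the velocity and $p$ the pressure. We assume throughout that the vorticity $\omega=\curl u=\partial_1u_2-\partial_2u_1$ is bounded, and we ask for no decay of it. The Biot--Savart law is then unavailable, and the velocity may grow at infinity.

Two families of solutions without vorticity show what can go wrong:
\begin{equation}\label{e:Examples}
\begin{aligned}
u&=U(t), & p&=-U'(t)\cdot x,\\
u&=\sigma(t)(x_1,-x_2), & p&=-\tfrac12\sigma'(t)(x_1^2-x_2^2)-\tfrac12\sigma(t)^2|x|^2.
\end{aligned}
\end{equation}
Both start from rest when $U(0)=0$ and $\sigma(0)=0$. The first is the fluid at rest, seen from an accelerating frame. Kelliher \cite{K} proved that this is the only ambiguity when the velocity is bounded: every solution is the one found by Serfati \cite{Serfati,AKLL}, seen from some frame. The second family is a strain imposed from infinity. No change of frame removes it, but it grows linearly.

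One would therefore hope that for every $u^0=o(|x|)$ with bounded vorticity there is a solution with $u=o(|x|)$, unique up to a change of frame. We show that both halves of this statement are false, and that they fail only by a logarithm. Let $S_h$ be the space of velocities with bounded vorticity and size $O(h(|x|))$. Two conditions on $h$ arise:
\begin{align}
h(r)&=O(r/\log r)\quad\text{as }r\to\infty, \tag{L}\label{L}\\
\int_1^\infty\frac{h(r)}{r^2}\,dr&<\infty. \tag{D}\label{D}
\end{align}
The second implies the first. Both hold for $h(r)=(1+r)^\alpha$ whenever $0\le\alpha<1$. We prove the following.
\begin{itemize}
\item Under \eqref{L}, each $u^0\in S_h$ has a global solution in $S_h$, unique up to a change of frame. If \eqref{L} fails, some smooth $u^0\in S_h$ has no solution in $S_h$ on any time interval.
\item Under \eqref{D}, every sublinear solution that starts in $S_h$ stays in $S_h$, and so is the solution just described. If \eqref{D} fails, some smooth $u^0\in S_h$ has a continuum of sublinear solutions, no two related by a change of frame.
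\end{itemize}
We also give a smooth $u^0=O(|x|/\sqrt{\log|x|})$ that has no sublinear solution at all.

Here is the informal reason for these thresholds. Put $\eps_j=h(2^j)/2^j$. Through the pressure, the fluid at distance $2^j$ gives the fluid near the origin an acceleration of size $2^j\eps_j^2$. These accelerations cease to be summable at $h(r)=r^{1/2}$. To leading order, however, they are uniform in space, and they disappear in a frame that moves with a fluid particle. What remains is a strain, produced at the rate $\eps_j^2$. The class $S_h$ can accommodate the total strain if $\sum_{k\ge j}\eps_k^2\le C\eps_j$, and this is equivalent to \eqref{L}. A strain arriving from farther out also deforms the vorticity at distance $2^j$, and is thereby modified by a relative amount $\eps_j$. If $\sum\eps_j=\infty$, which is the negation of \eqref{D}, a strain that vanishes at infinity can build up to a nonzero one at the origin.

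\medskip

We turn to earlier work. Yudovich's theory \cite{Y} covers bounded, integrable vorticity. For bounded velocity and vorticity, see \cite{Serfati,AKLL,K}. Cozzi and Kelliher \cite{CK} introduced the spaces $S_h$. They proved local existence when $\int^\infty h^2r^{-2}\,dr<\infty$, and uniqueness among Lagrangian solutions that satisfy the Serfati identity. They point out that the characterization in \cite{K} does not readily extend to growing velocities. The strongest result we know of is that of Cobb and Koch \cite{CobbKoch}. They obtain global existence for growth $|x|^\alpha$, $\alpha<1/2$, measured in a Morrey norm, and uniqueness under a far-field condition. They suggest that $1/2$ is not optimal. Iyer, Lopes Filho, and Nussenzveig Lopes \cite{ILL} list even local well-posedness at or above square-root growth as open.

Faster growth has been reached under additional hypotheses. Benedetto, Marchioro, and Pulvirenti \cite{BMP} allow any $\alpha<1$ if $\omega\in L^p\cap L^\infty$ with $\alpha p<2$. Elgindi and Jeong \cite{EJ} allow linear growth for solutions with $m$-fold rotational symmetry, $m\ge3$. Chae and Wolf \cite{CW} allow linear growth for data in a Campanato-type subspace of the Lipschitz functions, with the pressure prescribed at infinity, and prove local well-posedness and a continuation criterion.

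We borrow several tools. The splitting of the Biot--Savart kernel is Serfati's, and the idea of starting from a renormalized Biot--Savart law is from \cite{K}. The normalization $u(t,0)=0$ is used in \cite{CW}. Local energy estimates for non-decaying flows appear in \cite{Zelik,CobbKoch}. The new point in ours is that the energy is measured modulo harmonic fields, so that the estimate is insensitive to strain from infinity. Our uniqueness proof compares flow maps, as in \cite{Serfati,AKLL,EJ,CK}. The counterexamples use a version of the Key Lemma of Kiselev and \v{S}ver\'ak \cite{KS}, at infinity instead of at a point.

\medskip

The results are stated in Section~\ref{S:Results}, and Section~\ref{S:Background} collects preliminary facts. We characterize the velocity in Section~\ref{S:Velocity}, prove existence and uniqueness in Section~\ref{S:Existence}, and treat the pressure in Section~\ref{S:Pressure}. The counterexamples occupy Section~\ref{S:Sharp}. Section~\ref{S:Afterword} contains closing comments, and Appendix~\ref{A:Lemmas} three auxiliary lemmas.

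\section{Statement of results}\label{S:Results}

\noindent We write $x^\perp=(-x_2,x_1)$, $\nabla^\perp=(-\partial_2,\partial_1)$, and $K(x)=x^\perp/(2\pi|x|^2)$. The open disc of radius $R$ about $x$ is $B_R(x)$, and $B_R=B_R(0)$. We fix a radial $a\in C_c^\infty(B_2)$ with $0\le a\le1$ and $a=1$ on $B_1$, and set $a_R=a(\cdot/R)$.

\begin{definition}
A \emph{growth function} is a continuous, nondecreasing $h\colon[0,\infty)\to(0,\infty)$ such that
\[
\eps(r):=h(r)/r
\]
is nonincreasing and tends to $0$ as $r\to\infty$. The space $S_h$ consists of the continuous divergence-free fields $u$ on $\R^2$ with
\[
\norm{u}_{S_h}=\sup_x\frac{|u(x)|}{h(|x|)}+\norm{\curl u}_{L^\infty}<\infty .
\]
\end{definition}

Every continuous, positive, concave function that is $o(r)$ is a growth function. We will often use that $h(\kappa r)\le\kappa h(r)$ for $\kappa\ge1$.

\begin{definition}\label{D:Sol}
A \emph{solution} on $[0,T]$ is a divergence-free field $u\in C([0,T]\times\R^2)$ whose vorticity is bounded and satisfies $\partial_t\omega+\dv(u\omega)=0$ in the sense of distributions. We set
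\[
M(t,R)=\sup_{B_R}|u(t)|,\qquad m(R)=\sup_{0\le t\le T}\frac{M(t,R)}R .
\]
The solution is \emph{sublinear} if $m(R)\to0$ as $R\to\infty$, and \emph{centered} if $u(t,0)=0$ for all $t$. For $U\in C([0,T];\R^2)$, the solution
\[
u_U(t,x)=u\Big(t,x-\int_0^tU(s)\,ds\Big)+U(t)
\]
is said to be obtained from $u$ by a \emph{change of frame}.
\end{definition}

Nothing is assumed about the pressure, or about transport by the flow map. We write $\omega^0=\curl u^0$. The first two theorems extend the characterization and the existence and uniqueness theorem of \cite{K}, where $h\equiv1$.

\begin{theorem}[Characterization of solutions]\label{T:Char}
Let $h$ be a growth function satisfying \eqref{D}, and let $u$ be any sublinear solution on $[0,T]$ with $u(0)=u^0\in S_h$. There is $U_\infty\in C([0,T];\R^2)$, with $U_\infty(0)=0$, such that the following hold.
\begin{enumerate}[(i)]
\item Growth: $u\in L^\infty(0,T;S_h)$.
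\item Renormalized Biot--Savart law: locally uniformly in $(t,x)$,
\begin{equation}\label{e:BS}
u(t,x)=u(t,0)+\lim_{R\to\infty}\int a_R(y)\big(K(x-y)-K(-y)\big)\omega(t,y)\,dy .
\end{equation}
\item Renormalized Serfati identity: with $\mathcal L=\nabla\nabla^\perp[(1-a)K]$, taken componentwise in $K$,
\begin{equation}\label{e:Serfati}
\begin{split}
u(t,x)-u^0(x)&=U_\infty(t)+(aK)*(\omega(t)-\omega^0)(x)\\
&\quad-\int_0^t\!\!\int\big(\mathcal L(x-y)-\mathcal L(-y)\big):(u\otimes u)(s,y)\,dy\,ds .
\end{split}
\end{equation}
\item Pressure: \eqref{e:Euler} holds in the sense of distributions for a pressure $p$ such that $\nabla p+U_\infty'$ is a function bounded by $Ch(|x|)$.
\end{enumerate}
If $h$ satisfies only \eqref{L}, then (ii)--(iv) hold for every solution that satisfies (i).
\end{theorem}

\begin{theorem}[Existence and uniqueness]\label{T:Exist}
Let $h$ be a growth function satisfying \eqref{L}, and let $u^0\in S_h$. There is a solution $u$ with $u(0)=u^0$, defined for all $t\ge0$, that lies in $L^\infty(0,T;S_h)$ for every $T$. The solutions in $L^\infty(0,T;S_h)$ with initial velocity $u^0$ are exactly the fields $u_U$ with $U(0)=0$. If $h$ satisfies \eqref{D}, there are no other sublinear solutions with this initial velocity.
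\end{theorem}

The next two theorems show that neither \eqref{L} nor \eqref{D} can be weakened.

\begin{theorem}[Failure of existence]\label{T:NonExist}
Let $h$ be a growth function for which \eqref{L} fails. There is a smooth $u^0\in S_h$ with the following properties, for every $T>0$.
\begin{enumerate}[(a)]
\item No solution in $L^\infty(0,T;S_h)$ has initial velocity $u^0$.
\item If $h(r)=(e+r)/\sqrt{\log(e+r)}$, no sublinear solution on $[0,T]$ has initial velocity $u^0$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Failure of uniqueness]\label{T:NonUnique}
Let $h$ be a growth function for which \eqref{D} fails. There are a smooth $u^0\in S_h$ and centered sublinear solutions $u^{[c]}$ on $[0,1]$, $0\le c\le 1/2$, all with initial velocity $u^0$, no two of which are related by a change of frame on any interval $[0,T]$, $0<T\le1$. The initial vorticity tends to zero at infinity, is odd in $x_1$ and in $x_2$, and is invariant under rotation by $\pi/2$.
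\end{theorem}

\begin{remark}
When $\int^\infty h^2r^{-2}\,dr<\infty$, the term containing $\mathcal L(-y)$ in \eqref{e:Serfati} converges by itself and can be absorbed into $U_\infty$. This gives the Serfati identity in the form found in \cite{K}.
\end{remark}

\section{Background material}\label{S:Background}

\noindent We identify $\R^2$ with $\mathbb C$ when convenient, and write $\partial=\frac12(\partial_1-i\partial_2)$. A divergence-free field $u=u_1+iu_2$ satisfies
\begin{equation}\label{e:Complex}
\partial u=\tfrac i2\,\omega,\qquad \omega u=-i\,\partial(u^2).
\end{equation}
A field is \emph{harmonic} if it is divergence-free and curl-free, that is, antiholomorphic. We have $K(z)=i/(2\pi\bar z)$, and $1/(\pi\bar z)$ is the fundamental solution of $\partial$. We set $\eps_j=\eps(2^j)$, $\Omega=\norm{\omega}_{L^\infty}$, and
\[
\ell(s)=s\log(e+1/s),
\]
an increasing concave function with $\ell(0)=0$.

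\begin{lemma}\label{L:Sums}
Condition \eqref{D} implies \eqref{L}, and \eqref{L} implies
\begin{equation}\label{e:Sum}
\sum_{k\ge0}\eps(2^kR)^2\le C\eps(R)\qquad(R\ge1).
\end{equation}
Conversely, if \eqref{e:Sum} holds for $R=2^j$ and all large $j$, then \eqref{L} holds.
\end{lemma}

\begin{proof}
Under \eqref{D}, monotonicity gives $\frac12\eps(r)\log r\le\int_{\sqrt r}^r\eps(\rho)\,d\rho/\rho\to0$. Under \eqref{L}, $\eps(2^kR)\le\min\{\eps(R),C/(k+1)\}$, so the sum in \eqref{e:Sum} is at most $\int_0^\infty\min\{\eps(R),C/s\}^2\,ds=2C\eps(R)$.

For the converse, let $\tau_j=\sum_{k\ge j}\eps_k^2\le C\eps_j$. Then $\tau_{j+1}^{-1}-\tau_j^{-1}\ge\eps_j^2/\tau_j^2\ge C^{-2}$, so $\tau_j=O(1/j)$. Since $j\eps_{2j}^2\le\tau_j$, we get $\eps_j=O(1/j)$.
\end{proof}

\begin{lemma}\label{L:Kernel}
Let $X,Y$ be measure-preserving homeomorphisms of $\R^2$ with $|X-Y|\le d$ on a set $W$ of measure at most $R^2$. Then for all $x$,
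\begin{gather*}
\int_W|K(x-X(y))|\,dy\le CR,\\
\int_W|K(x-X(y))-K(x-Y(y))|\,dy\le CR\,\ell(d/R).
\end{gather*}
\end{lemma}

\begin{proof}
The first bound follows by rearrangement. In the second, the set where $|x-X(y)|\le2d$ contributes at most $Cd$, by the first bound. Elsewhere the integrand is at most $Cd(d+|x-X(y)|)^{-2}$, and by rearrangement this contributes at most $Cd\log(1+R/d)$.
\end{proof}

\begin{lemma}\label{L:Local}
Let $u$ be continuous and divergence-free with bounded vorticity. Put $M(R)=\sup_{B_R}|u|$ and $v_R=K*(a_R\omega)$. Then
\begin{gather}
|v_R-a_Ru|\le CM(2R)\ \text{ on }\R^2,\quad |\nabla(v_R-u)|\le \frac{CM(2R)}R\ \text{ on }B_{R/2},\label{e:Local}\\
|u(x)-u(y)|\le C\big(\Omega R+M(4R)\big)\,\ell(|x-y|/R)\quad\text{for }x,y\in B_R,\label{e:LL}\\
\norm{\nabla u}_{L^6(B_R)}\le CR^{1/3}\big(\Omega+M(4R)/R\big).\label{e:CZ}
\end{gather}
Moreover, with $\mu_R=R^{-2}\mu(\cdot/R)$, where $\mu(x)=-a'(|x|)/(2\pi|x|)$ is smooth, radial, and of integral one,
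\begin{equation}\label{e:Moll}
u=(a_RK)*\omega+\mu_R*u .
\end{equation}
\end{lemma}

\begin{proof}
Since $\partial(a_Ru)=\frac i2a_R\omega+u\,\partial a_R$, we have
\[
a_Ru=v_R+\frac1{\pi\bar z}*(u\,\partial a_R).
\]
The function $u\,\partial a_R$ is supported in $R\le|z|\le2R$ and is bounded by $CM(2R)/R$. This gives \eqref{e:Local}. Evaluating the identity at the origin for translates of $u$ gives \eqref{e:Moll}. For \eqref{e:LL} and \eqref{e:CZ}, write $u=v_{2R}+(u-v_{2R})$ and use \eqref{e:Local} for the second term. For the first use, respectively, Lemma~\ref{L:Kernel} with translations and the Calder\'on--Zygmund inequality.
\end{proof}

Let $u$ be a solution. By the continuity of $u$, we have $\norm{\omega(t)}_{L^\infty}\le\Omega$ for every $t$. For $\varphi\in C_c^\infty(\R^2)$,
\begin{equation}\label{e:Weak}
\int\varphi\,(\omega(t)-\omega^0)=\int_0^t\cN(u(s),\varphi)\,ds,
\end{equation}
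where, after an integration by parts,
\begin{equation}\label{e:N}
\cN(u,\varphi)=\int\omega\,u\cdot\nabla\varphi=-\int\nabla\nabla^\perp\varphi:(u\otimes u)=i\int\big(u^2\partial^2\varphi-\bar u^2\bar\partial^2\varphi\big).
\end{equation}

Suppose that $u$ is sublinear. By \eqref{e:LL} and Osgood's criterion it has a unique flow $X(t,\cdot)$, which consists of measure-preserving homeomorphisms. By DiPerna and Lions \cite{DL}, bounded weak solutions of the transport equation are unique when the field is divergence-free, lies in $L^1(0,T;W^{1,1}_{loc})$, and is bounded by $C(1+|x|)$. Hence
\[
\omega(t,X(t,y))=\omega^0(y).
\]

The choice $U(t)=-\partial_tX(t,0)$ makes $u_U$ centered, with initial velocity $u^0-u^0(0)$. We call it the \emph{centered version} of $u$. If $u$ and $u_U$ are both centered, then $-\int_0^tU$ is a trajectory of $u$ starting at the origin, so $U=0$. Changes of frame satisfy $(u_U)_{\tilde U}=u_{U+\tilde U}$. They preserve sublinearity and membership in $L^\infty(0,T;S_h)$.

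\section{Characterization of the velocity}\label{S:Velocity}

\noindent We prove (i)--(iii) of Theorem~\ref{T:Char} in three steps.
\begin{enumerate}
\item Every sublinear solution satisfies \eqref{e:BS} and a conditionally convergent Serfati identity (Section~\ref{S:Identities}).
\item Its mean-square distance on $B_R$ from the harmonic fields remains $O(h(R))$, whatever the size of the harmonic part (Section~\ref{S:Energy}).
\item The form $\cN$ vanishes on harmonic fields. So step 2 bounds the far field in the Serfati identity linearly in the velocity, and Gr\"onwall's lemma applies (Section~\ref{S:Growth}).
\end{enumerate}

\subsection{The Biot--Savart law and the Serfati identity}\label{S:Identities}

For $x\in\R^2$ and $\lambda>0$, define
\[
k_\lambda=(1-a_\lambda)K,\qquad \Phi(y)=k_\lambda(x-y)-k_\lambda(-y).
\]

\begin{prop}\label{P:Identities}
Every sublinear solution satisfies \eqref{e:BS}. With $\delta u=u(t)-u^0$ and $\delta\omega=\omega(t)-\omega^0$, it also satisfies
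\begin{equation}\label{e:PreSerfati}
\begin{split}
\delta u(x)-\delta u(0)&=(a_\lambda K)*\delta\omega(x)-(a_\lambda K)*\delta\omega(0)\\
&\quad+\lim_{\rho\to\infty}\int_0^t\cN(u(s),a_\rho\Phi)\,ds .
\end{split}
\end{equation}
\end{prop}

\begin{proof}
By \eqref{e:Local}, for $|x|<R/2$,
\begin{equation}\label{e:BSRate}
|u(t,x)-u(t,0)-v_R(t,x)+v_R(t,0)|\le C|x|\,m(2R).
\end{equation}
This proves \eqref{e:BS}. Now subtract \eqref{e:BS} at time $0$ from \eqref{e:BS} at time $t$, split $K=a_\lambda K+k_\lambda$, and apply \eqref{e:Weak} to $\varphi=a_\rho\Phi$.
\end{proof}

We will decompose the limit dyadically. For $|x|\le R$ and $\rho\ge4R$, let
\[
\varphi_\rho(y)=(a_{2\rho}-a_\rho)(y)\big(K(x-y)-K(-y)\big).
\]
This equals $(a_{2\rho}-a_\rho)\Phi$ if $\lambda\le R$. By the mean value theorem,
\begin{equation}\label{e:Dyadic}
\varphi_\rho\in C_c^\infty(B_{4\rho}),\qquad|\nabla^2\varphi_\rho|\le CR\rho^{-4}.
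\end{equation}

\subsection{Local energy modulo harmonic fields}\label{S:Energy}

We give $H^1_0(B_R)$ the norm $\norm{\nabla\cdot}_{L^2}$ and $H^{-1}(B_R)$ the dual norm, and we set
\[
b(t,R)=R^{-1}\norm{\omega(t)}_{H^{-1}(B_R)} .
\]
Let $\psi\in H^1_0(B_R)$ solve $\Delta\psi=\omega(t)$. Then on $B_R$,
\begin{equation}\label{e:Hodge}
u(t)=w+H,\qquad w=\nabla^\perp\psi,\qquad H\text{ harmonic}.
\end{equation}
The two terms are orthogonal in $L^2(B_R)$, so
\begin{equation}\label{e:HodgeBounds}
\norm w_{L^2(B_R)}=R\,b(t,R),\qquad\norm w_{L^2(B_R)}+\norm H_{L^2(B_R)}\le CR\,M(t,R).
\end{equation}

\begin{prop}\label{P:Energy}
Let $h$ be any growth function. Let $u$ be a solution on $[0,T]$ with $|u^0(x)|\le Ah(|x|)$ and with $m(R)\le1$ for $R\ge R_0$. Then, for an absolute constant $C$,
\[
b(t,R)\le CAe^{Ct}h(R)\qquad(R\ge R_0,\ 0\le t\le T).
\]
\end{prop}

\begin{proof}
Fix $R\ge R_0$, let $\chi=a_R$, and write $\norm\cdot$ for the norm of $L^2(B_{4R})$. Let $\psi,w,H$ be given by \eqref{e:Hodge} on $B_{4R}$. Since $M(t,4R)\le4R$, \eqref{e:HodgeBounds} and interior estimates for harmonic functions give
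\begin{equation}\label{e:Interior}
|H|+R|\nabla H|+|w|\le CR\quad\text{on }B_{2R}.
\end{equation}

Let $\mathcal E(t)=\norm{\chi\omega(t)}^2_{H^{-1}(B_{4R})}$. By Poincar\'e's inequality, multiplication by $\chi$ is bounded on $H^1_0(B_{4R})$ uniformly in $R$. Hence
\begin{equation}\label{e:Compare}
R^2b(t,R)^2\le\mathcal E(t)\le CR^2b(t,4R)^2 .
\end{equation}
By \eqref{e:Weak}, $t\mapsto\chi\omega(t)$ is Lipschitz with values in $H^{-1}(B_{4R})$. If $\zeta\in H^1_0(B_{4R})$ solves $\Delta\zeta=\chi\omega(t)$, then for almost every $t$,
\[
\mathcal E'(t)=-2\int\omega\,u\cdot\nabla(\chi\zeta).
\]

The function $\varrho=\zeta-\chi\psi\in H^1_0(B_{4R})$ satisfies $\Delta\varrho=-2\nabla\chi\cdot\nabla\psi-\psi\Delta\chi$. Poincar\'e's inequality and $H^2$ regularity on the disc give
\[
\norm{\nabla^2\varrho}+R^{-1}\norm{\nabla\varrho}+R^{-2}\norm\varrho\le CR^{-1}\norm w .
\]
Therefore $\nabla(\chi\zeta)=\chi^2\nabla\psi+Z$, where $Z=\psi\nabla(\chi^2)+\nabla(\chi\varrho)$ is compactly supported in $B_{2R}$ and
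\begin{equation}\label{e:Z}
\norm Z+R\norm{\nabla Z}\le C\norm w .
\end{equation}
Since $w\cdot\nabla\psi=0$, we have $u\cdot\nabla\psi=H\cdot\nabla\psi=H^\perp\cdot w$. Thus
\[
-\tfrac12\mathcal E'(t)=\int\omega\,w\cdot(\chi^2H^\perp+Z)+\int\omega\,H\cdot Z .
\]
On $B_{4R}$ we have $\omega=\curl w$, and so $\omega w=-i\partial(w^2)$ by \eqref{e:Complex}. We integrate by parts in both integrals and use \eqref{e:Interior} and \eqref{e:Z}:
\[
|\mathcal E'(t)|\le C\int_{B_{2R}}|w|^2\big(1+|\nabla Z|\big)+\norm w\,\norm{\nabla(H\cdot Z)}\le C\norm w^2 .
\]

With \eqref{e:HodgeBounds} and \eqref{e:Compare}, this gives
\[
b(t,R)^2\le C_0A^2h(R)^2+C_0\int_0^tb(s,4R)^2\,ds\qquad(R\ge R_0).
\]
Iterate $n$ times, using $h(4^kR)\le4^kh(R)$ and $b(s,4^nR)\le C4^nR$. We obtain
\[
b(t,R)^2\le C_0A^2h(R)^2e^{16C_0t}+CR^2\frac{(16C_0t)^n}{n!},
\]
and the last term vanishes as $n\to\infty$.
\end{proof}

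\subsection{Growth of the velocity}\label{S:Growth}

\begin{prop}\label{P:Growth}
Let $u$ be a centered sublinear solution on $[0,T]$ with $|u^0(x)|\le Ah(|x|)$, $|\omega|\le\Omega$, and $m(R)\le1$ for $R\ge R_0$, where $R_0\ge1$. Assume either that \eqref{D} holds, or that \eqref{L} holds and $u$ is bounded. Then
\[
M(t,R)\le C_1h(R)\qquad(R\ge R_0,\ 0\le t\le T),
\]
where $C_1\ge A$ depends only on $h,A,\Omega,T$ and is nondecreasing in $T$. In particular, $C_1$ does not depend on $R_0$.
\end{prop}

\begin{proof}
Let $R\ge R_0$, $|x|\le R$, and $0<\lambda\le R$. In \eqref{e:PreSerfati}, write
\[
a_{2^nR}\Phi=a_{4R}\Phi+\sum_{k=2}^{n-1}\varphi_{2^kR}.
\]
Since $|\nabla^jk_\lambda(y)|\le C(\lambda+|y|)^{-1-j}$, we have $\norm{\nabla^2(a_{4R}\Phi)}_{L^1}\le C/\lambda$. So $|\cN(u(s),a_{4R}\Phi)|\le CM(s,8R)^2/\lambda$.

For the other terms, use \eqref{e:Hodge} on $B_{4\rho}$. The field $H$ has no vorticity, so $\cN(H,\varphi_\rho)=0$. By \eqref{e:Dyadic} and \eqref{e:HodgeBounds},
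\begin{align*}
|\cN(u(s),\varphi_\rho)|&=\Big|\int\nabla\nabla^\perp\varphi_\rho:(u\otimes u-H\otimes H)\Big|\\
&\le CR\rho^{-2}\,b(s,4\rho)M(s,4\rho).
\end{align*}
As $\norm{a_\lambda K}_{L^1}\le C\lambda$ and $\delta u(0)=0$, we conclude that
\begin{equation}\label{e:Main}
\begin{split}
M(t,R)\le Ah(R)&+C\Omega\lambda+\frac C\lambda\int_0^tM(s,8R)^2\,ds\\
&+CR\int_0^t\sum_{k\ge4}\frac{b(s,2^kR)\,M(s,2^kR)}{(2^kR)^2}\,ds .
\end{split}
\end{equation}
Let $G=(\int_0^tM(s,8R)^2ds)^{1/2}\le8R\sqrt T$. Choose $\lambda=G/(8+8\sqrt T)\le R$, or let $\lambda\to0$ if $G=0$. The two terms involving $\lambda$ are then at most $C(\Omega+1+\sqrt T)G$.

Take $\delta>0$ in the case of \eqref{D}, and $\delta=0$ in the other case. In both cases
\[
Q(t)=\sup_{R\ge R_0}\frac{M(t,R)}{h(R)+\delta R}
\]
is bounded on $[0,T]$. By Proposition~\ref{P:Energy}, the sum in \eqref{e:Main} is at most
\[
CAe^{CT}Q(s)\sum_{k\ge4}\eps(2^kR)\big(\eps(2^kR)+\delta\big)\le C(h)Ae^{CT}Q(s)\big(\eps(R)+\delta\big).
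\]
Here we used \eqref{e:Sum} and, when $\delta>0$, the convergence of $\sum\eps_k$. Hence
\[
Q(t)\le A+C'\Big(\int_0^tQ(s)^2\,ds\Big)^{1/2},
\]
where $C'=C'(h,A,\Omega,T)$ is nondecreasing in $T$. Square, apply Gr\"onwall's lemma, and let $\delta\to0$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{T:Char} (i)--(iii)}]
The centered version of $u$ is sublinear, so it satisfies the hypotheses of Proposition~\ref{P:Growth} for some $R_0$. This gives (i). From now on we use only (i) and \eqref{L}. Property (ii) is part of Proposition~\ref{P:Identities}.

For (iii), take $\lambda=1$ in \eqref{e:PreSerfati}. Using \eqref{e:Moll}, set
\begin{equation}\label{e:Uinf}
U_\infty(t)=\delta u(0)-(aK)*\delta\omega(0)=\mu*(u(t)-u^0)(0).
\end{equation}
This function is continuous and vanishes at $t=0$. For large $|y|$ we have $|\nabla^j\Phi(y)|\le C|x||y|^{-2-j}$. So the terms of $\cN(u,a_\rho\Phi)=-\int\nabla\nabla^\perp(a_\rho\Phi):(u\otimes u)$ in which a derivative falls on $a_\rho$ are $O(|x|\eps(\rho)^2)$. By \eqref{e:Sum} and dominated convergence, the remaining term gives the integral in \eqref{e:Serfati}.
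\end{proof}

\section{Existence and uniqueness}\label{S:Existence}

\noindent We begin with uniqueness. Under \eqref{L}, the far field costs one logarithm, which is no more than the near field does.

\begin{prop}\label{P:Unique}
Assume \eqref{L}. Two centered solutions $u,\tilde u\in L^\infty(0,T;S_h)$ with the same initial velocity are equal.
\end{prop}

\begin{proof}
Constants here depend only on $h$, $T$, and the norms of the two solutions. Their flows $X,\tilde X$ change $1+|y|$ by a bounded factor. The functions
\[
\xi(t)=\sup_y\frac{|X(t,y)-\tilde X(t,y)|}{1+|y|},\qquad d(t)=\sup_x\frac{|u(t,x)-\tilde u(t,x)|}{1+|x|}
\]
are bounded, and \eqref{e:LL} gives
\begin{equation}\label{e:xi}
\xi(t)\le C\int_0^t\big(\ell(\xi(s))+d(s)\big)\,ds .
\end{equation}

Fix $x$ and let $R=1+|x|$. By \eqref{e:BS} and \eqref{e:Weak},
\[
(u-\tilde u)(t,x)=g(x)-g(0)+\sum_{k\ge2}\int_0^t\big(\cN(u,\varphi_{2^kR})-\cN(\tilde u,\varphi_{2^kR})\big)\,ds,
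\]
where $g=K*(a_{4R}(\omega-\tilde\omega)(t))$. Since both vorticities are transported,
\[
g(z)=\int\big[a_{4R}(X)K(z-X)-a_{4R}(\tilde X)K(z-\tilde X)\big]\omega^0(y)\,dy .
\]
Only $|y|\le CR$ contributes, and there $|X-\tilde X|\le CR\xi(t)$. Lemma~\ref{L:Kernel} and the bound $|\nabla a_{4R}|\le C/R$ give $|g|\le CR\,\ell(\xi(t))$.

By \eqref{e:Dyadic} and \eqref{L}, the $k$th integrand in the sum is at most
\[
CR\,\eps(2^kR)\min\{d(s),\eps(2^kR)\}\le CR\,k^{-1}\min\{d(s),k^{-1}\}.
\]
Since $\sum_kk^{-1}\min\{d,k^{-1}\}\le C\ell(d)$, we obtain
\begin{equation}\label{e:d}
d(t)\le C\ell(\xi(t))+C\int_0^t\ell(d(s))\,ds .
\end{equation}

For $q\ge1$ and $s\ge0$ we have $\ell(s)\le2q(s+e^{-q})$. Put $Y(t)=e^{-q}+\xi(t)+\int_0^td(s)\,ds$. Then \eqref{e:d} gives $d\le CqY$, and then \eqref{e:xi} gives $Y(t)\le e^{-q}+Cq\int_0^tY$. So $Y(t)\le e^{q(Ct-1)}$. Letting $q\to\infty$ shows that $u=\tilde u$ for $t<1/C$. Finitely many repetitions cover $[0,T]$.
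\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{T:Exist}}]
For existence we may assume $u^0(0)=0$, after a change of frame with constant $U$. Fix $T$. Let $u^{(n)}$ be the centered version of the solution with initial velocity $v_n=K*(a_n\omega^0)$, given by Lemma~\ref{L:Yudovich} with $\sigma_\infty=0$. It is bounded, its vorticity is bounded by $\Omega=\norm{\omega^0}_{L^\infty}$, and its initial velocity is $v_n-v_n(0)$. By \eqref{e:Local},
\[
|v_n(x)-v_n(0)-a_n(x)u^0(x)|\le C\norm{u^0}_{S_h}h(n)\min\{1,|x|/n\}\le C\norm{u^0}_{S_h}h(|x|).
\]
So $|u^{(n)}(0,x)|\le Ah(|x|)$, with $A$ independent of $n$.

Let $C_1=C_1(h,A,\Omega,T)$ be as in Proposition~\ref{P:Growth}, and choose $R_0\ge1$ with $C_1\eps(R_0)\le1/2$. The function
\[
f(t)=\sup_{R\ge R_0}R^{-1}\sup_{B_R}|u^{(n)}(t)|
\]
is continuous, because $u^{(n)}$ is bounded and continuous, and $f(0)\le1/2$. If $f\le1$ on $[0,t]$, then Proposition~\ref{P:Growth} on that interval gives $f\le1/2$ there. Hence $f\le1/2$ on $[0,T]$, and so $|u^{(n)}|\le C_1h(R)$ on $[0,T]\times B_R$ for all $R\ge R_0$ and all $n$.

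By Lemma~\ref{L:Compact}, a subsequence converges to a centered solution in $L^\infty(0,T;S_h)$. Its initial velocity is $u^0$, by \eqref{e:Local}. By Proposition~\ref{P:Unique}, the solutions obtained for different $T$ agree, and so define a global solution.

Two solutions in $L^\infty(0,T;S_h)$ with the same initial velocity have the same centered version, by Proposition~\ref{P:Unique}. So they differ by a change of frame with $U(0)=0$. The last assertion follows from Theorem~\ref{T:Char}(i).
\end{proof}

\section{The pressure}\label{S:Pressure}

\noindent The usual integral for $\nabla p$ may diverge once $u$ grows like $|x|^{1/2}$. We therefore subtract its value at the origin, and then identify the result by Liouville's theorem.

\begin{proof}[\textbf{Proof of Theorem~\ref{T:Char} (iv)}]
Let $F=u\otimes u$ and $f=\dv\dv F=\sum_{i,j}\partial_iu_j\,\partial_ju_i$. With $\Gamma_\lambda=\nabla\nabla[(1-a_\lambda)K^\perp]$, define at each time
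\begin{equation}\label{e:P}
\begin{split}
P(x)&=(a_\lambda K^\perp)*f(x)-(a_\lambda K^\perp)*f(0)\\
&\quad+\int\big(\Gamma_\lambda(x-y)-\Gamma_\lambda(-y)\big):F(y)\,dy .
\end{split}
\end{equation}
The last integral converges by \eqref{e:Sum}. If $F$ is replaced by $a_\rho F$, and $f$ by $f_\rho=\dv\dv(a_\rho F)$, the right side becomes $K^\perp*f_\rho(x)-K^\perp*f_\rho(0)$. Recall that $K^\perp=-\nabla(2\pi)^{-1}\log|x|$. Letting $\rho\to\infty$, we see that $P$ does not depend on $\lambda$, that $\curl P=0$, and that $\dv P=-f$.

Given $x$, take $R=1+|x|$ and $\lambda=\min\{R,h(R)\}$, which is comparable to $h(R)$. By H\"older's inequality and translates of \eqref{e:CZ}, each of the first two terms of \eqref{e:P} is at most
\[
C\norm{a_\lambda K}_{L^{3/2}}\,\lambda^{2/3}\big(\Omega+h(R)/\lambda\big)^2\le C\lambda .
\]
In the integral, the region $|y|\le4R$ contributes at most $Ch(R)^2/\lambda$. The rest contributes at most $CR\sum_{k\ge0}\eps(2^kR)^2$. By \eqref{e:Sum}, $|P(t,x)|\le Ch(R)\le Ch(|x|)$.

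The field
\[
W(t)=u(t)-u^0+\int_0^t(\dv F+P)\,ds
\]
is divergence-free, and it is curl-free by \eqref{e:Weak}. By the mean value property, $W(t,x)=\mu_R*W(t)(x)=O(h(R))$ with $R=1+|x|$. Liouville's theorem shows that $W(t)$ is constant in space. So, by \eqref{e:Uinf},
\[
W(t)=\mu*W(t)(0)=U_\infty(t)+\int_0^t\beta(s)\,ds,
\]
where $\beta(s)=\mu*(\dv F+P)(s,0)$ is bounded. Differentiating in time gives \eqref{e:Euler} with $\nabla p=-U_\infty'-\beta+P$.
\end{proof}

\section{Sharpness of the growth conditions}\label{S:Sharp}

\subsection{Failure of existence}

We place a rescaled copy of one fixed flow in each dyadic annulus $\cA_j=\{2^j<|x|<2^{j+1}\}$, in such a way that the strains they produce all have the same sign.

\begin{proof}[\textbf{Proof of Theorem~\ref{T:NonExist}}]
Fix a nonzero real $g_0\in C_c^\infty((1,2))$, and set
\[
g(r)=\sum_{j\ge0}h(2^j)g_0(2^{-j}r),\qquad u^0=\nabla^\perp\big(g(|x|)x_1\big).
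\]
Then $u^0$ vanishes on $B_1$, and $|\nabla^ku^0(x)|\le C_kh(|x|)|x|^{-k}$. So $u^0\in S_h$. Also, $\omega^0(-x)=-\omega^0(x)$. Suppose that $u$ is a sublinear solution on $[0,T]$ with this initial velocity. Constants below may depend on $u$ and $T$, and all estimates are uniform in $t$. In complex notation, define
\[
I_j(v)=\int_{\cA_j}v^2z^{-4},
\]
the integral being with respect to area.

\emph{Step 1: an upper bound.} For $J'>J$, use $\varphi=(a_{2^{J'}}-a_{2^J})z^{-2}$ in \eqref{e:Weak}. The function $\bar\partial\varphi$ is supported in the closures of $\cA_J$ and $\cA_{J'}$. Since $\omega=2i\bar\partial\bar u$,
\[
\Big|\int\varphi\,\omega(t)\Big|\le C\big(m(2^{J+1})+m(2^{J'+1})\big).
\]
By the last expression in \eqref{e:N},
\[
\cN(u,\varphi)=6i\sum_{j=J}^{J'-1}I_j(u)+O\big(m(2^{J+1})^2+m(2^{J'+1})^2\big).
\]
As $m$ is bounded on $[1,\infty)$, it follows that
\begin{equation}\label{e:Upper}
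\Big|\sum_{j=J}^{J'-1}\int_0^TI_j(u(t))\,dt\Big|\le C\big(m(2^{J+1})+m(2^{J'+1})\big).
\end{equation}

\emph{Step 2: the main term.} With $z=re^{i\theta}$,
\[
u^0=i\big(g+\tfrac12rg'+\tfrac12rg'e^{2i\theta}\big).
\]
A field $H$ that is harmonic in $B_{2^{j+2}}$ contains only the angular modes $e^{-in\theta}$, $n\ge0$. The integral $I_j(v)$ sees only the mode $e^{4i\theta}$ of $v^2$. Hence, for every such $H$,
\begin{equation}\label{e:MainTerm}
I_j(u^0+H)=-\frac\pi2\int_{2^j}^{2^{j+1}}g'(r)^2\,\frac{dr}r=-c_0\eps_j^2,
\end{equation}
where $c_0>0$ depends only on $g_0$.

\emph{Step 3: the remainder.} For a bounded function $f$ we have, on $\cA_j$,
\begin{equation}\label{e:Annulus}
|K*(1_{B_{2^{j+2}}}f)|\le C2^{-j}\int_{B_{2^{j-1}}}|f|+C2^j\sup_{2^{j-1}\le|y|\le2^{j+2}}|f(y)| .
\end{equation}
By sublinearity, a particle at $y$ has moved a distance $o(|y|)$ since time $0$. The bound on $\nabla\omega^0$ then gives $\omega(t,y)-\omega^0(y)=o(\eps(|y|))$. Let
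\[
w_j=K*\big(1_{B_{2^{j+2}}}(\omega(t)-\omega^0)\big).
\]
Since $h$ is nondecreasing, \eqref{e:Annulus} gives $w_j=o(h(2^j))$ on $\cA_j$. The field $u(t)-u^0-w_j$ is harmonic in $B_{2^{j+2}}$, so \eqref{e:MainTerm} gives $I_j(u(t)-w_j)=-c_0\eps_j^2$. Therefore
\begin{equation}\label{e:Ij}
I_j(u(t))=-c_0\eps_j^2+2\int_{\cA_j}u(t)\,w_j\,z^{-4}+o(\eps_j^2).
\end{equation}

\emph{Step 4: proof of (a).} If $u\in L^\infty(0,T;S_h)$, the integral in \eqref{e:Ij} is $o(\eps_j^2)$, and $m(R)\le C\eps(R)$. Letting $J'\to\infty$ in \eqref{e:Upper} gives $\sum_{j\ge J}\eps_j^2\le C\eps_J$ for all large $J$. By Lemma~\ref{L:Sums}, \eqref{L} holds, contrary to hypothesis.

\emph{Step 5: proof of (b).} Now $\sum\eps_j^2=\infty$. By \eqref{e:Upper}, we reach a contradiction if the integral in \eqref{e:Ij} is again $o(\eps_j^2)$.

We have $|\omega(t,y)|\le C\log^{-1/2}(e+|y|)$. Apply Lemma~\ref{L:Key} to $a_\rho\omega(t)$ and let $\rho\to\infty$, using \eqref{e:BS}. The coefficients supplied by the lemma stay bounded, because the limit in \eqref{e:BS} exists, and so they converge along a subsequence. Since $u(t,0)$ is bounded, we get for each $t$ and each $r\ge1$ a complex number $\sigma(t,r)$ with
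\begin{equation}\label{e:AlmostLinear}
|u(t,z)-\sigma(t,r)\bar z|\le Ch(r)\qquad(|z|\le r).
\end{equation}
In particular, $|\sigma(t,r)|\le m(r)+C\eps(r)\to0$ as $r\to\infty$.

Let $|y|$ be large, and let $z_\pm(s)$ be the trajectories with $z_\pm(t)=\pm y$. By \eqref{e:AlmostLinear} with $r=2|y|$,
\[
|(z_++z_-)'|\le C|z_++z_-|+Ch(|y|).
\]
So $|z_+(0)+z_-(0)|\le Ch(|y|)$. As $\omega^0$ is odd,
\[
\omega(t,y)+\omega(t,-y)=\omega^0(z_+(0))-\omega^0(-z_-(0))=O\big(\eps(|y|)^2\big).
\]
The kernel $K$ is odd, so the odd part of $w_j$ is generated by the even part of $\omega(t)$. By \eqref{e:Annulus}, it is $O(2^j\eps_j^2)$ on $\cA_j$.

Now insert \eqref{e:AlmostLinear}, with $r=2^{j+1}$, into the integral in \eqref{e:Ij}. The error $O(h(r))$ contributes $o(\eps_j^2)$. The term $\sigma\bar z$ pairs only with the odd part of $w_j$, and so contributes $O(|\sigma|\eps_j^2)=o(\eps_j^2)$.
\end{proof}

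\subsection{Failure of uniqueness}

Let $(Vf)(t)=\int_0^tf$. This operator has norm at most $1$ on $C([0,T])$ when $T\le1$. We will choose the vorticity so that the strain $\sigma$ felt at radius $r$ approximately satisfies $\partial_s\sigma=-V\sigma$, where $s=s(r)$ increases slowly to infinity. This equation has nonzero solutions that vanish both at $t=0$ and at $s=\infty$. Indeed, for $\gamma(t)=t$,
\[
(e^{-sV}\gamma)(t)=\sum_{k\ge0}\frac{(-s)^kt^{k+1}}{k!\,(k+1)!}=\sqrt{t/s}\;J_1(2\sqrt{st}).
\]
The Bessel function satisfies $|J_1(x)|\le\min\{1,|x|/2\}$, so
\begin{equation}\label{e:Bessel}
\norm{e^{-sV}\gamma}_{C([0,1])}\le\min\{1,s^{-1/2}\}.
\end{equation}

In this subsection,
\[
E(r)=\frac1{\log(e+r)},\qquad\kappa(y)=\frac{y_1y_2}{\pi|y|^4},\qquad\Lambda_\phi y=(e^\phi y_1,e^{-\phi}y_2).
\]
The following lemma provides angular profiles whose response to a strain is almost linear.

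\begin{lemma}\label{L:Profile}
For each $\delta>0$ there is a finite real linear combination $g$ of the functions $\sin4l\theta$, $l\ge1$, such that
\[
\Big|\int_0^{2\pi}\kappa(\Lambda_\phi e^{i\theta})g(\theta)\,d\theta-\phi\Big|\le\delta\qquad(|\phi|\le1).
\]
\end{lemma}

\begin{proof}
Let $\tau=\tanh\phi$. We have $\Lambda_\phi e^{i\theta}=e^{i\theta}(1+\tau e^{-2i\theta})\cosh\phi$ and $\kappa(z)=-(2\pi)^{-1}\operatorname{Im}z^{-2}$. Hence
\[
\kappa(\Lambda_\phi e^{i\theta})=\frac{1-\tau^2}{2\pi}\sum_{k\ge1}k(-\tau)^{k-1}\sin2k\theta .
\]
For $g=\sin4l\theta$ the integral is therefore $-l(1-\tau^2)\tau^{2l-1}$. By the Weierstrass theorem, the odd function $(1-\tau^2)^{-1}\operatorname{artanh}\tau$ is a uniform limit of odd polynomials on $|\tau|\le\tanh1$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{T:NonUnique}}]
Let $\eta\in(0,1/2]$ be a small absolute constant, to be fixed below. The constants $C$ in this proof are absolute.

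\emph{Step 1: the initial velocity.} The function $\tilde\eps=\min\{\eps,E\}$ is nonincreasing, and $\int_1^\infty\tilde\eps\,dr/r=\infty$. Otherwise $\tilde\eps(r)\log r\to0$, as in Lemma~\ref{L:Sums}. Then $\tilde\eps=\eps$ for large $r$, and \eqref{D} would hold.

For $n\ge1$, let $g_n$ be given by Lemma~\ref{L:Profile} with $\delta=\eta e^{-2n}$. Because the integral of $\tilde\eps$ diverges, we can choose $1=r_0<r_1<\cdots\to\infty$ and a smooth $\alpha\ge0$, vanishing on $[0,1]$ and near each $r_n$, such that
\[
\alpha\le\frac{\eta\,\tilde\eps}{1+\norm{g_n}_{L^\infty}}\ \text{ on }[r_{n-1},r_n],\qquad\int_{r_{n-1}}^{r_n}\alpha(r)\,\frac{dr}r=1 .
\]
Set $\omega^0(re^{i\theta})=\alpha(r)g_n(\theta)$ for $r_{n-1}\le r\le r_n$, and $\omega^0=0$ on $B_1$. This function is smooth, has the stated symmetries, and satisfies $|\omega^0(y)|\le\eta\tilde\eps(|y|)$. Define
\[
s(r)=\int_1^r\alpha(\rho)\,\frac{d\rho}\rho .
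\]
Then $s(r_n)=n$. Since $\alpha\le E/2$, we also have
\begin{equation}\label{e:sSlow}
e^{s(r)}\le CE(r)^{-1/2}.
\end{equation}

Let $\omega^0_N=1_{B_{r_N}}\omega^0$. Averaging the kernel over the four rotations, as in \cite{EJ}, gives
\[
K*\omega_N^0(z)=\frac i{2\pi}\int\frac{\bar z^3}{\bar z^4-\bar\zeta^4}\,\omega^0_N(\zeta)\,d\zeta .
\]
Since $|\omega^0(\zeta)|\le\eps(|\zeta|)$, each of the regions $|\zeta|<|z|/2$, $|z|/2\le|\zeta|\le2|z|$, and $|\zeta|>2|z|$ contributes at most $Ch(|z|)$. The region $|\zeta|>\rho\ge2|z|$ contributes at most $C|z|^3\rho^{-2}$. So $K*\omega^0_N$ converges locally uniformly to a field $u^0\in S_h$ with vorticity $\omega^0$. It is smooth by elliptic regularity.

\emph{Step 2: approximate solutions.} Fix $c\in[0,1/2]$ and $N\ge1$. Let $u$ be the solution on $[0,1]$ given by Lemma~\ref{L:Yudovich} for the initial vorticity $\omega^0_N$ and the external strain
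\[
\sigma_\infty=c\,e^{-NV}\gamma .
\]
Its vorticity is odd in each variable, so $u$ is centered. Its initial velocity is $K*\omega^0_N$, since $\sigma_\infty(0)=0$. Let $X$ be its flow. For $1\le r\le r_N$, define
\[
\sigma(t,r)=\sigma_\infty(t)+\int_{|y|>r}\kappa(X(t,y))\,\omega^0_N(y)\,dy,\qquad\phi(\cdot,r)=V\sigma(\cdot,r).
\]
These functions are continuous, and $\sigma(0,r)=0$ because each $g_n$ is orthogonal to $\sin2\theta$. Let $t_*\in(0,1]$ be the largest time such that, on $[0,t_*]$,
\begin{equation}\label{e:Boot}
|\sigma(t,r)|\le1,\qquad e^{-2}\le\frac{|X(t,y)|}{|y|}\le e^2\qquad(1\le r,|y|\le r_N).
\end{equation}

\emph{Step 3: the flow is almost linear on each circle.} Let $t\le t_*$ and $1\le r\le r_N$. By \eqref{e:Boot}, $|\omega(t,x)|\le C\eta E(|x|)$. On the support of $\omega_N^0$, the conditions $|y|>r$ and $|X(t,y)|>r$ differ only where $e^{-2}r\le|y|\le e^2r$. That region contributes at most $C\eta E(r)$ to the integral defining $\sigma$. So Lemma~\ref{L:Key} gives
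\begin{equation}\label{e:Linear}
|u(t,z)-\sigma(t,r)\bar z|\le C\eta rE(r)\qquad(|z|\le e^2r).
\end{equation}
The flow of the field $\sigma(t,r)\bar z$ is $\Lambda_{\phi(t,r)}$, and $|\phi|\le1$. By Duhamel's formula,
\begin{equation}\label{e:FlowLinear}
|X(t,y)-\Lambda_{\phi(t,r)}y|\le C\eta rE(r)\qquad(|y|=r).
\end{equation}
For small $\eta$, this shows that the bounds on $X$ in \eqref{e:Boot} are strict.

\emph{Step 4: the equation for the strain.} By \eqref{e:FlowLinear}, $|\kappa(X(t,y))-\kappa(\Lambda_{\phi(t,r)}y)|\le C\eta E(r)r^{-2}$ for $|y|=r$. We write the integral defining $\sigma$ in polar coordinates and use the choice of $g_n$, noting that $s\le n$ on $[r_{n-1},r_n]$. This gives
\[
r\,\partial_r\sigma=-\alpha(r)V\sigma-\mathcal R,\qquad|\mathcal R(t,r)|\le C\eta^2E(r)^2+\eta\,\alpha(r)e^{-2s(r)},
\]
with $\sigma(\cdot,r_N)=c\,e^{-NV}\gamma$. Solving this linear equation in $C([0,t_*])$, we find
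\begin{equation}\label{e:Duhamel}
\sigma(\cdot,r)=c\,e^{-s(r)V}\gamma+\int_r^{r_N}e^{(s(\rho)-s(r))V}\mathcal R(\cdot,\rho)\,\frac{d\rho}\rho .
\end{equation}
Let $\norm\cdot$ be the norm of $C([0,t_*])$, and put $\Theta(r)=E(r)^{1/2}+e^{-s(r)}$. This function is bounded and tends to $0$. By \eqref{e:sSlow},
\[
\int_r^{r_N}e^{s(\rho)}\norm{\mathcal R(\cdot,\rho)}\,\frac{d\rho}\rho\le C\eta\int_r^\infty\big(E^{3/2}+\alpha e^{-s}\big)\frac{d\rho}\rho\le C\eta\,\Theta(r).
\]
From \eqref{e:Duhamel} and \eqref{e:Bessel} we conclude that
\begin{align}
\norm{\sigma(\cdot,r)}&\le\tfrac12\min\{1,s(r)^{-1/2}\}+C\eta\,\Theta(r),\label{e:Decay}\\
\norm{e^{s(r)V}\sigma(\cdot,r)-c\gamma}&\le C\eta\,\Theta(r).\label{e:Recover}
\end{align}
For small $\eta$, \eqref{e:Decay} shows that the bound on $\sigma$ in \eqref{e:Boot} is also strict. We fix such an $\eta$. Then $t_*=1$.

\emph{Step 5: the limit.} By \eqref{e:Linear} and \eqref{e:Decay}, we have $m(r)\le s(r)^{-1/2}+C\Theta(r)$ for $r_1\le r\le r_N$. The right side is independent of $N$ and tends to $0$. By Lemma~\ref{L:Compact}, a subsequence converges as $N\to\infty$ to a centered sublinear solution $u^{[c]}$ with initial velocity $u^0$.

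Let $G_c(t,r)=r^{-1}u_1^{[c]}(t,(r,0))$. Passing to the limit in \eqref{e:Linear} and \eqref{e:Recover}, and using \eqref{e:sSlow}, we get
\[
\norm{e^{s(r)V}G_c(\cdot,r)-c\gamma}_{C([0,1])}\le C\Theta(r)\to0\qquad(r\to\infty).
\]
The values of $e^{sV}G$ on $[0,T]$ depend only on those of $G$ on $[0,T]$. So $c$ is determined by the restriction of $u^{[c]}$ to any interval $[0,T]$ with $T>0$. Distinct centered solutions are not related by a change of frame, as we saw in Section~\ref{S:Background}.
\end{proof}

\section{Afterword}\label{S:Afterword}

\noindent We close with comments on two earlier lines of work and on what remains open.

\subsection{Relation to the work of Cobb and Koch}

In \cite{CobbKoch}, growth is measured by the condition $\norm u_{L^2(B_R)}\le CR^{1+\alpha}$ for $R\ge1$. Suppose that this holds for some $0\le\alpha<1$ and that the vorticity is bounded. Then \eqref{e:Moll}, at the scale $(1+|x|)^{(1+\alpha)/2}$, gives $|u(x)|\le C(1+|x|)^{(1+\alpha)/2}$. This growth satisfies \eqref{D}. So Theorem~\ref{T:Exist} gives global existence, and uniqueness up to a change of frame, for these data in the whole range $\alpha<1$. In particular it applies to the random shear flows of \cite{ILL}, and to their perturbations by compactly supported bounded vorticity. We have not sought analogs of the polynomial-in-time bounds of \cite{CobbKoch}, or of the $BMO$ bound on the pressure in \cite{K}.

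\subsection{Relation to the work of Elgindi and Jeong}

The initial vorticity in Theorem~\ref{T:NonUnique} is smooth and four-fold symmetric, so by \cite{EJ} it has exactly one four-fold symmetric solution. Thus all but at most one of the solutions $u^{[c]}$ break the symmetry. In the uniqueness theorem of \cite{EJ}, the assumption that the solution is symmetric therefore cannot be replaced by sublinear growth, even for centered solutions. Our solutions do remain odd in each variable. So two-fold symmetry, whose study for nearly linear growth was proposed in \cite{CK}, does not restore uniqueness among sublinear solutions.

\subsection{Beyond the thresholds}

When \eqref{L} fails, well-posedness in $S_h$ is lost through non-existence. We do not know the exact growth at which uniqueness within $S_h$, taken by itself, is lost. Nor do we know where, between $r/\log r$ and $r/\sqrt{\log r}$, it ceases to be true that every initial velocity has some sublinear solution.

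\appendix

\section{Some lemmas}\label{A:Lemmas}

\noindent The first lemma is the existence part of Yudovich's theorem, with an external strain added.

\begin{lemma}\label{L:Yudovich}
Let $\omega^0$ be bounded with compact support, and let $\sigma_\infty\in C([0,T];\R)$. There is a solution of the form
\[
u(t,z)=K*\omega(t)(z)+\sigma_\infty(t)\bar z,\qquad\omega(t)=\omega^0\circ X(t)^{-1},
\]
where $X$ is the flow of $u$ and $K*\omega$ is bounded. If $\omega^0$ is odd in $x_1$ and in $x_2$, the solution can be chosen so that $\omega(t)$ is too.
\end{lemma}

\begin{proof}
Let $\mathcal C$ be the set of continuous divergence-free fields $v$ on $[0,T]\times\R^2$ with $|v|\le C_0$ and $|v(t,x)-v(t,y)|\le C_0\ell(|x-y|)$. In the odd case, we require also that $v$ commute with the two coordinate reflections. This set is convex, and closed under locally uniform convergence.

Let $X_v$ be the flow of $v+\sigma_\infty\bar z$, and set $\mathcal Tv(t)=K*(\omega^0\circ X_v(t)^{-1})$. By Lemma~\ref{L:Kernel}, $\mathcal T$ maps $\mathcal C$ into itself if $C_0=C_0(\omega^0)$ is large. Trajectories starting in $\supp\omega^0$ have uniformly bounded speed, so the same lemma gives $\norm{\mathcal Tv(t)-\mathcal Tv(t')}_{L^\infty}\le C\ell(|t-t'|)$. Hence $\mathcal T(\mathcal C)$ is relatively compact. By Osgood's lemma, $X_v$ depends continuously on $v$, and by Lemma~\ref{L:Kernel} so does $\mathcal Tv$. The Schauder--Tychonoff theorem gives a fixed point.
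\end{proof}

\begin{lemma}\label{L:Compact}
Let $u^{(n)}$ be centered solutions on $[0,T]$ with uniformly bounded vorticities. Suppose that the corresponding functions of Definition~\ref{D:Sol} satisfy
\[
\lim_{R\to\infty}\limsup_{n\to\infty}m^{(n)}(R)=0.
\]
Then a subsequence converges locally uniformly to a centered sublinear solution.
\end{lemma}

\begin{proof}
The sequence is locally uniformly bounded. For fixed $R$, the fields $v_R^{(n)}=K*(a_R\omega^{(n)})$ are uniformly bounded and equicontinuous in $x$, by Lemma~\ref{L:Kernel}. Splitting $K=a_\lambda K+k_\lambda$ and applying \eqref{e:Weak} to the second part gives
\[
|v_R^{(n)}(t,x)-v_R^{(n)}(t',x)|\le C\lambda+C(R,\lambda)|t-t'|
\]
for every $\lambda>0$. So they are equicontinuous in $t$ as well. Pass to a subsequence along which $v_R^{(n)}$ converges locally uniformly for every integer $R\ge1$. The estimate \eqref{e:BSRate} holds for any solution, and it shows that $(u^{(n)})$ is then locally uniformly Cauchy. The vorticities converge weak-$*$, so the vorticity equation passes to the limit.
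\end{proof}

The last lemma is a variant of the Key Lemma of \cite{KS}.

\begin{lemma}\label{L:Key}
Let $E(r)=\log^{-\nu}(e+r)$, where $\nu=1/2$ or $1$. Let $f$ be real and compactly supported, with $|f(y)|\le E(|y|)$. For $r\ge1$ and $|z|\le8r$,
\[
|K*f(z)-K*f(0)-\sigma\bar z|\le CrE(r),\qquad\sigma=-\frac i{2\pi}\int_{|\zeta|>r}\frac{f(\zeta)}{\bar\zeta^2}\,d\zeta,
\]
with $C$ absolute. If $f$ is odd in each variable, then $K*f(0)=0$ and
\[
\sigma=\frac1\pi\int_{|y|>r}\frac{y_1y_2}{|y|^4}f(y)\,dy .
\]
\end{lemma}

\begin{proof}
By rearrangement, the disc $|\zeta|\le16r$ contributes at most $C\int_0^{16r}E\le CrE(r)$ to each of $K*f(z)$ and $K*f(0)$. It contributes at most $CrE(r)$ to $\sigma\bar z$. For $|\zeta|>16r$,
\[
\Big|\frac1{\bar z-\bar\zeta}+\frac1{\bar\zeta}+\frac{\bar z}{\bar\zeta^2}\Big|=\frac{|z|^2}{|\zeta|^2|z-\zeta|}\le\frac{Cr^2}{|\zeta|^3},
\]
so this region also contributes at most $CrE(r)$. The last assertion follows by symmetry.
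\end{proof}

\end{document}
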